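# Unbounded solutions for Duffing equation with quasi-periodic forcing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Duffing equation $\ddot x+x^3=p(\theta+\omega t)$ can have solutions tending to infinity with $p$ real analytic on $\mathbb T^d$, $d\ge3$, and that it has such solutions for a generic pair $(p,\omega)\in C^\infty(\mathbb T^d)\times\mathbb R^d$, $d\ge 2$.

## 1. Introduction

In the 1960s, Littlewood [12] asked whether a superlinear oscillator with bounded forcing has only bounded solutions. The model case is
$$\ddot x+x^3=q(t).\tag{1.1}$$

In 1976, Morris [16] gave a positive answer for continuous periodic $q$. In 1987, Dieckerhoff and Zehnder [5] treated polynomial potentials with smooth periodic coefficients.

In 2017, Yuan [22] lowered the regularity of these coefficients to a Hölder condition. He smooths them at a scale tied to the amplitude, averages the smooth part finitely many times, and keeps the rough part as an error.

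In 1995, Levi and Zehnder [11] turned to quasi-periodic time dependence, which includes
$$\ddot x+x^3=p(\theta+\omega t),\qquad p:\mathbb T^d\to\mathbb R,\quad \omega\in\mathbb R^d,\quad \mathbb T=\mathbb R/\mathbb Z.\tag{1.2}$$
They proved boundedness for smooth $p$ and Diophantine $\omega$, and showed that boundedness can fail without quasi-periodicity.

In 2016, Wang and You [20] extended boundedness to two Liouvillean frequencies, provided they are not super-Liouvillean.

In 2019, Schließauf [18], following Kunze and Ortega [9], dropped all arithmetic conditions. He showed that, for almost every $\theta$, the *escaping* solutions form a null set. These are the solutions with $|x(t)|+|\dot x(t)|\to\infty$ as $t\to+\infty$.

To my knowledge, it has remained open whether (1.2) with smooth $p$ can have any unbounded solution, that is, whether an arithmetic condition is needed at all. We show that it is needed.

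**Theorem 1.1.** *Let $d\ge3$. Let $\mathcal X$ be $C^\gamma(\mathbb T^d)$ with $\gamma>9$, or $C^\infty(\mathbb T^d)$, or the Banach space of real analytic functions on $\mathbb T^d$ that are bounded and holomorphic in a fixed strip. For each $p$ in a residual subset of $\mathcal X$, there is a dense set of rationally independent $\omega\in\mathbb R^d$ such that (1.2) has an escaping solution for every $\theta$.*

**Theorem 1.2.** *Let $d\ge2$. For a residual set of pairs $(p,\omega)\in C^\infty(\mathbb T^d)\times\mathbb R^d$, equation (1.2) has an escaping solution for every $\theta$.*

**Remark 1.** The proofs give no explicit pair $(p,\omega)$, and they do not decide the case of analytic $p$ with exactly two frequencies.

For rational $\omega$, equation (1.2) is a family of periodic equations indexed by $\theta$, and each has many invariant curves. We show that no single area is enclosed by such a curve for all $\theta$ at once. For nearby irrational $\omega$, this allows solutions to drift. In Theorem 1.1 the tool is Yuan's smoothing and averaging, which we use to compute the rotation number accurately enough to see its dependence on $\theta$.

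Several other ideas are borrowed:

- The drift mechanism is that of Mather [13] and Bernard [3]. Drift for families of twist maps was studied by Moeckel [15] and Le Calvez [10].
- The use of superdifferentials in Section 5 follows Bernard and Contreras [4].
- Interlacing two Liouville scales goes back to Yoccoz [21] and Fayad [7].
- Imitating Lie brackets by fast controls is a classical device of control theory [8, 19].

## 2. Action-Angle Variables

Fix $B\in\mathbb N$. All forcings $q$ below are $C^2$ and satisfy $\sup|q|<B$. We write $p_\theta(t)=p(\theta+\omega t)$, and $\langle\cdot\rangle$ denotes a mean value.

Let $(X(\phi),Y(\phi))$, $\phi\in\mathbb T$, be the orbit of $\ddot x+x^3=0$ that encloses unit area, with its period rescaled to $1$. Then $X$ is analytic and $\langle X\rangle=0$. The symplectic change $x=I^{1/3}X(\phi)$, $\dot x=I^{2/3}Y(\phi)$ gives (1.1) the Hamiltonian
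$$H_q=\kappa I^{4/3}-q(t)I^{1/3}X(\phi),\qquad \kappa>0.$$
A graph $I=g(\phi)$ encloses the area $\int g$, which we call its *class*.

Choose $I_0=I_0(B)$ large. Extend $\kappa I^{4/3}$ from $I\ge I_0/4$ to a smooth superlinear function $h$ on $\mathbb R$ with $h''>0$. Multiply the forcing term by $\chi(I/I_0)$, where $\chi$ is smooth, equals $0$ below $1/2$, and equals $1$ above $1$. The new Hamiltonian, still written $H_q$, is a Tonelli Hamiltonian. Its orbits in $I\ge I_0$ solve (1.1). Let $L$ be its Lagrangian and $\Phi_s^t$ its flow.

For $I\ge I_0/4$,
$$H_{II}\asymp I^{-2/3},\qquad H_{I\phi}=O(I^{-2/3}),\qquad H_\phi,\ H_{\phi\phi}=O(I^{1/3}).$$
In the variables $(\delta\phi,\,I(s)^{-2/3}\delta I)$, the linearized equation on $[s,s+1]$ is therefore a positive shear of size $\asymp1$, up to $O(I_0^{-1/3})$. Hence $\Phi_s^t$ is a monotone twist map for $0<t-s\le1$. Moreover
$$\phi(s+1)-\phi(s)=h'(I(s+1))+O(1).\tag{2.1}$$

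A curve $\xi$ in $\mathbb T$ is a *$c$-minimizer* if, on each compact subinterval, it minimizes $\int(L-c\dot\xi)\,dt$ among curves in $\mathbb T$ with the same endpoints.

**Lemma 2.1.** *There is $c_*=c_*(B)$ such that, for $c\ge c_*$, every $c$-minimizer on an interval of length at least $1$ satisfies $|I-c|\le Cc^{2/3}$ and $I\ge2I_0$.*

*Proof.* Let $S$ generate $\Phi_s^{s+1}$. The function $S(\xi(s),\phi)-c\phi$ is no smaller at $\phi=\xi(s+1)\pm1$ than at $\xi(s+1)$. So it has a critical point within distance $1$ of $\xi(s+1)$, and this point gives an orbit with final action $c$. By (2.1), $|h'(I(s+1))-h'(c)|\le C$. Since $\dot I=O(I^{1/3})$, the claim follows. ∎

A *$c$-graph* for $q$ is a continuous graph $\Gamma$ of class $c$ such that $\Phi_0^t\Gamma$ is a graph for every $t\in\mathbb R$. We use the following standard facts [2, 3, 6, 14].

**(F1)** The orbits of a $c$-graph are $c$-minimizers. In a compact annulus, a graph whose images at times $\pm1$ are graphs obeys a Lipschitz bound that depends only on $B$ and the annulus. Consequently, if $c_j\to c\ge c_*$ and $q_j\to q$ locally uniformly, then $c_j$-graphs for $q_j$ subconverge to a $c$-graph for $q$.

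Suppose now that $q$ is $T$-periodic, and let $F=\Phi_0^T$.

**(F2)** Mather's function $\alpha_q(c)$ is convex and $C^1$, and $\alpha_q'(c)$ is continuous in $(c,q)$. If a $T$-periodic $C^1$ function $u$ satisfies
$$|u_t+H_q(\phi,c+u_\phi,t)-E(t)|\le R$$
for some $T$-periodic $E$, then $|\alpha_q(c)-\langle E\rangle|\le R$.

**(F3)** A $c$-minimizer on $\mathbb R$ is a minimal orbit with rotation number $\varrho=T\alpha_q'(c)$.

- If $\varrho$ is irrational, the lifts of the minimal orbits with this rotation number are pairwise disjoint.
- If $\varrho=P/Q$ in lowest terms, the minimal periodic orbits are the minimizers of the action among loops of type $(P,Q)$, and they are $c$-minimizers. Every other minimal orbit with this rotation number lies strictly between two adjacent periodic ones. It is either *advancing*, from the lower to the upper one, or *receding*. Advancing orbits are pairwise disjoint, and so are receding ones.

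## 3. Approximation Lemma and Averaging

We need the following form of Jackson's theorem; see [17] and [22, Theorem 3.1].

**Lemma 3.1.** *Let $q\in C^\gamma(\mathbb R)$, $\gamma\ge1$, and $0<\varepsilon\le1$. There is a real analytic $q_\varepsilon$, with the same periods as $q$, such that*
$$|q-q_\varepsilon|\le C\varepsilon^\gamma,\qquad |q_\varepsilon^{(j)}|\le C_j\varepsilon^{1-j}\quad(j\ge1).$$
*The constants depend only on $\gamma$, $j$ and $\|q\|_{C^\gamma}$.*

**Proposition 3.2.** *Let $\gamma>9$ and let $q$ be periodic. As $c\to\infty$,*
$$\alpha_q'(c)=\frac43\kappa c^{1/3}+\frac{\langle X^2\rangle}{12\kappa}\,\langle q^2\rangle\,c^{-5/3}+o(c^{-5/3}).$$
*The error is uniform for bounded $\|q\|_{C^\gamma}$, regardless of the period.*

*Proof.* Let $A$ be large, and let $c=a^3$ with $A/2\le a\le2A$. Fix $\delta\in(0,1)$ with $(1-\delta)\gamma>9$. Put
$$\varepsilon=A^{\delta-1},\qquad \mu_j=a^{-3-j}q_\varepsilon^{(j)}(t).$$
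Then $a^{-1}\partial_t\mu_j=\mu_{j+1}$, and Lemma 3.1 gives
$$|\mu_0|\le CA^{-3},\qquad |\mu_j|\le C_jA^{-4-\delta(j-1)}\quad(j\ge1).\tag{3.1}$$
For $u=c\,w(\phi,t)$,
$$u_t+H_{q_\varepsilon}(\phi,c+u_\phi,t)=a^4\Big[a^{-1}w_t+\kappa(1+w_\phi)^{4/3}-\mu_0(1+w_\phi)^{1/3}X\Big].\tag{3.2}$$

Give $\mu_j$ the weight $3+j$. We make the bracket equal to $E=\kappa+\sum E_m$ by taking $w=\sum w_m$, where $w_m$ and $E_m$ are polynomials in the $\mu_j$ of weight $m\ge3$. At weight $m$ the equation is
$$\tfrac43\kappa\,\partial_\phi w_m+\Pi_m=E_m,$$
where $\Pi_m$ is known from the earlier steps. We take for $E_m$ the $\phi$-mean of $\Pi_m$, and for $w_m$ the solution with zero mean.

Since $X$ and $w_t$ have zero $\phi$-mean, $E$ has no terms linear in the $\mu_j$. From $\partial_\phi w_3=3\mu_0X/(4\kappa)$, the coefficient of $\mu_0^2$ in $E$ is
$$\Big(\frac1{8\kappa}-\frac1{4\kappa}\Big)\langle X^2\rangle=-\frac{\langle X^2\rangle}{8\kappa}.$$
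By (3.1), every other nonconstant monomial of $E$ is $O(A^{-7})$.

A monomial of weight $m$ is also $O(A^{-\delta m})$. Stop at a fixed weight $N\ge(\gamma+4)/\delta$. The error in (3.2) is then $O(A^{-\gamma})$. Restoring the rough part $q-q_\varepsilon$ adds $O(A\varepsilon^\gamma)$. By (F2),
$$|\alpha_q(c)-\bar\alpha(c)|\le CR,\qquad \bar\alpha(c)=a^4\langle E\rangle,\qquad R=A^{1-(1-\delta)\gamma}.$$

For fixed $\varepsilon$, the function $\bar\alpha$ is a finite sum of powers of $c$. Termwise differentiation shows that $\bar\alpha'$ has the asserted expansion with error $O(A^{-6})$, and that $\bar\alpha''=O(A^{-2})$. Since $\alpha_q$ is convex, difference quotients with step $A\sqrt R$ give
$$|\alpha_q'(A^3)-\bar\alpha'(A^3)|\le C\sqrt R/A=o(A^{-5}).\qquad∎$$

## 4. A Criterion for Escape

Call $c\ge c_*$ *blocked* for $(p,\omega)$ if $p_\theta$ has a $c$-graph for every $\theta\in\mathbb T^d$. By (F1), the set of blocked triples $(c,p,\omega)$ is closed. Hence:

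$(*)$ *For a compact interval $\mathcal J\subset[c_*,\infty)$, the condition "no $c\in\mathcal J$ is blocked" is open in $(p,\omega)$.*

**Proposition 4.1.** *Suppose that $\omega$ is rationally independent and that no sufficiently large $c$ is blocked. Then (1.2) has an escaping solution for every $\theta$.*

*Proof.* For $u\in C(\mathbb T)$ put
$$\mathcal L^c_{s,t}u(\phi)=\min_{\xi(t)=\phi}\Big\{u(\xi(s))+\int_s^t(L-c\dot\xi)\Big\}.$$
By a minimizer of $\mathcal L^c_{s,t}u$ we mean a curve attaining this minimum for some $\phi$. Fix an unblocked $c>c_*$ and a phase $\theta^*$ with no $c$-graph.

*Step 1. There is $M\ge2$ such that, at the phase $\theta^*$ and for every $u$, the minimizers of $\mathcal L^c_{-M,M}u$ do not cover $\mathbb T$ at time $0$.*

Suppose they do cover it for some $u$. Two such minimizers that meet at an interior time coincide, since a minimizer has no corner. The function $u_0=\mathcal L^c_{-M,0}u$ is differentiable at their positions, and $I(0)=c+u_0'$. So the minimizers form a continuous graph of class $c$ at time $0$, and its images are graphs for $|t|<M$. If this happened for arbitrarily large $M$, the bounds in Lemma 2.1 and (F1) would give a $c$-graph in the limit.

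*Step 2. There are $\delta>0$ and a neighbourhood $\mathcal V$ of $\theta^*$ with the following property. Let the phase lie in $\mathcal V$, let $c',c''$ be within $\delta/2$ of $c$, and let $u_0=\mathcal L^{c'}_{-M-1,0}u$. Then there is a closed arc $J$ of positive length such that, whenever $|v-u_0|\le\delta$, no minimizer of $\mathcal L^{c''}_{0,M}v$ starts in $J$.*

Otherwise, take counterexamples with $\delta\to0$ and phases tending to $\theta^*$. The functions $\mathcal L^{c'}_{-M-1,-M}u$ are equi-Lipschitz, so they subconverge, modulo constants, to some $\tilde u$. Limits of minimizers are minimizers. Hence the minimizers of $\mathcal L^c_{-M,M}\tilde u$ meet every arc at time $0$. Their positions form a closed set, which contradicts Step 1.

*Step 3. The class can be changed from $c'$ to $c''$.*

Choose a smooth $\Psi$ on $\mathbb T$ with $|\Psi|\le1$ and $\Psi'=-1$ outside $J$. Put $v=u_0+(c''-c')\Psi$. A minimizer of $\mathcal L^{c''}_{0,M}v$ starts at some $\phi\notin J$. There the semiconcave function $v$ has a subgradient, so it is differentiable. The initial action is
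$$c''+v'(\phi)=c'+u_0'(\phi).$$
This is also the final action of the minimizer of $\mathcal L^{c'}_{-M-1,0}u$ ending at $\phi$. The two curves therefore join into one orbit.

*Step 4. Iteration.*

By compactness there are $c_1<c_2<\cdots\to\infty$ such that Step 2 applies to each pair $(c_j,c_{j+1})$, with data $M_j,\mathcal V_j$. The flow $\theta+\omega t$ is minimal. So we can choose times $0=t_0<t_1<\cdots$ with
$$\theta+\omega t_j\in\mathcal V_j,\qquad t_j-t_{j-1}\ge M_{j-1}+M_j+1,$$
where $M_0=0$. Start from $u=0$, apply $\mathcal L^{c_j}$ on $[t_{j-1},t_j]$, and perform Step 3 at $t_j$.

A minimizer traced back from time $t_N$ is an orbit that is a $c_j$-minimizer on $[t_{j-1},t_j]$ for each $j\le N$. By Lemma 2.1 it solves (1.2), and $|I-c_j|\le Cc_j^{2/3}$ on that interval. A limit of these orbits as $N\to\infty$ is an escaping solution. ∎

## 5. Rational Frequencies

In this section $\omega\in\mathbb Q^d\setminus\{0\}$, and $T>0$ is minimal with $T\omega\in\mathbb Z^d$. Thus every $p_\theta$ is $T$-periodic. We write $\varrho(c,\theta)=T\alpha_{p_\theta}'(c)$.

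### 5.1. Typical forcings

**Lemma 5.1.** *For a residual set of $p\in\mathcal X$, and for every $\theta$, any finitely many distinct solutions of (1.2) are linearly independent.*

*Proof.* Suppose $\sum b_\nu x_\nu\equiv0$ with $b\ne0$. For a polynomial $f(x,y)$ put
$$[f](t)=\sum b_\nu f(x_\nu,\dot x_\nu),\qquad \mathcal I=\{f:[f]\equiv0\},\qquad D=y\partial_x-x^3\partial_y.$$
For $f\in\mathcal I$, differentiation gives
$$[Df]+p_\theta\,[\partial_yf]=0.\tag{5.1}$$

Assume that $\partial_y\mathcal I\subset\mathcal I$. Then $\mathcal I$ is invariant under $D$, under $\partial_x=[\partial_y,D]$, and under $x^2\partial_y=-\frac13[\partial_x,D]$. We have $x\in\mathcal I$ and $x^2\partial_yDx^j=jx^{j+1}$, so $\mathcal I$ contains every $x^j$, $j\ge0$. At a time when the $x_\nu(t)$ are distinct, Vandermonde's determinant gives $b=0$, a contradiction.

Hence, for some $f\in\mathcal I$, equation (5.1) expresses $p_\theta$ on an interval as a rational function of the $x_\nu,\dot x_\nu$. These variables then solve an autonomous rational differential equation. It is determined, together with its solution, by finitely many real parameters: $b$, the coefficients of $f$, and the initial data.

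Shift $\theta$ so that the interval contains $[0,1/l]$. Bound the number of solutions, the degree of $f$, the parameters, the solutions and the reciprocal of the denominator by $l$. We find that $p_\theta|_{[0,1/l]}$ lies in a set $\mathcal E_l\subset C[0,1/l]$, which is a finite union of Lipschitz images of compact subsets of some $\mathbb R^{m}$.

The set of $p$ with $p_\theta|_{[0,1/l]}\in\mathcal E_l$ for some $\theta$ is closed. To see that it has no interior, take $k\in\mathbb Z^d$ with $k\cdot\omega\neq0$. Let $e$ range over real trigonometric polynomials in $k\cdot\theta$ of degree at most $m+d$. The restriction $e\mapsto e_\theta|_{[0,1/l]}$ is injective, uniformly in $\theta$. So those $e$ for which $p+e$ lies in our set form a finite union of Lipschitz images of subsets of $\mathbb T^d\times\mathbb R^m$. This is a null set. ∎

**Lemma 5.2.** *For a residual set of $p\in\mathcal X$ with $\sup|p|<B$, the following holds whenever $c\ge c_*$ and $\varrho(c,\theta)$ is rational. The forcing $p_\theta$ has at most $d+1$ minimal periodic orbits with this rotation number, and exactly one if $\theta\in\mathbb Q^d$.*

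*Proof.* Fix $P/Q$, and let $\mathcal T_K$ be the space of real trigonometric polynomials on $\mathbb T^d$ of degree at most $K$. For small $e\in\mathcal T_K$, let $m(\theta,e)$ be the least action of a loop of type $(P,Q)$ for the forcing $(p+e)_\theta$. The function $m$ is locally semiconcave.

Each minimizer gives a supergradient of $m$. For a minimizer in $I\ge I_0$, its $e$-component is the functional
$$e\longmapsto\int_0^Te_\theta(t)\,\bar x(t)\,dt,\qquad \bar x(t)=\sum_{i=0}^{Q-1}x(t+iT).\tag{5.2}$$

Consider those $p$ for which, at some $\theta$, the $e$-components of $d+2$ minimizers span a simplex of volume at least $1/l$. They form a closed set. By [1], the points where a semiconcave function on $\mathbb R^n$ has a superdifferential of dimension at least $k$ form a set of Hausdorff dimension at most $n-k$. Applied to $m$ with $k=d+1$, this shows that $p+e$ avoids our closed set for almost every small $e$. So that set is nowhere dense.

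In the same way, almost everywhere differentiability in $e$ shows that, for fixed $\theta$ and generic $p$, all minimizers have the same $e$-component.

Intersect over $K$, $l$, $P/Q$ and $\theta\in\mathbb Q^d$, and with the set from Lemma 5.1. The orbits in the statement lie in $I\ge I_0$, by (F3) and Lemma 2.1. By Lemma 5.1, distinct orbits have linearly independent functions $\bar x$. Their functionals (5.2) are then independent on $\mathcal T_K$ for large $K$. Both assertions follow. ∎

Call $p$ *typical* if Lemma 5.2 holds for all $\omega\in\mathbb Q^d\setminus\{0\}$ and all integers $B>\sup|p|$. Typical forcings are residual in $\mathcal X$.

### 5.2. Comparison of invariant graphs

An invariant graph carries a circle map, whose lift we denote by $f$. If its rotation number is $P/Q$, we call the graph *upper* if $f^Q\ge\mathrm{id}+P$ and *lower* if $f^Q\le\mathrm{id}+P$.

**Lemma 5.3.** *Let $q$ be $T$-periodic with period map $F$. Let $\Gamma_i=\{I=g_i(\phi)\}$, $i=1,2$, lie in a fixed compact annulus, and suppose that the $\Phi_0^t\Gamma_i$, $0\le t\le T$, are graphs with a fixed Lipschitz bound. Suppose that $\Gamma_i$ is invariant under a map $F_i$, whose lift is within $R$ of that of $F$ on $\Gamma_i$. If $g_1-g_2>CR^{1/4}$ somewhere, then there are $P,Q,\phi$ with*
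$$f_1^Q(\phi)>\phi+P>f_2^Q(\phi).$$
*The constant $C$ depends only on $B$, $T$, the annulus and the Lipschitz bound.*

*Proof.* Write $F$ as a composition of twist maps. Each factor induces an increasing map on the corresponding image of $\Gamma_1$, and preserves the distance to it up to a constant factor. This has the following consequence. If $z$ has angle $\phi$ and lies below $\Gamma_1$ at distance $\delta>C_1R$, then $Fz$ lies below $\Gamma_1$ at distance $\asymp\delta$, and its angle is at most $f_1(\phi)-\delta/C_1$. The symmetric statement holds above $\Gamma_2$.

Let $g_1-g_2\ge\eta$ at some point, with $\eta\le1$. Take a disc $U$ of radius $\lambda\eta$ midway between the graphs at that point, where $\lambda$ is a small constant. Let $W$ be the $C_1R$-neighbourhood of $\Gamma_1\cup\Gamma_2$, so that $|W|\le CR$. Let $n$ be a large constant multiple of $\eta^{-2}$.

If $\eta^4/R$ is large enough, then at least half of the points of $U$, by area, avoid $W$ for $n$ iterates. Their orbits stay between the graphs. By area preservation, one of them returns to $U$ at a time $Q\le n$.

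Let $\phi_0,\dots,\phi_Q$ be its lifted angles, so that $|\phi_Q-\phi_0-P|\le2\lambda\eta$ for some integer $P$. At each step $f_2(\phi_k)\le\phi_{k+1}\le f_1(\phi_k)$. At the last step both inequalities have margin at least $\eta/C$, with $C$ independent of $\lambda$. Hence
$$f_2^Q(\phi_0)+\eta/C\le\phi_Q\le f_1^Q(\phi_0)-\eta/C,$$
which proves the lemma for small $\lambda$. ∎

Taking $R=0$, we see that a given period map has at most one upper graph $\Gamma^+$ and one lower graph $\Gamma^-$ with a given rotation number, and that $\Gamma^-\le\Gamma^+$. Here, and below, we consider only invariant graphs whose images under the flow remain graphs.

### 5.3. Labels

Let $p$ be typical, let $\theta\in\mathbb Q^d$, and let $\Gamma$ be a $c$-graph for $p_\theta$ with $c\ge c_*$. We attach to $\Gamma$ a *label* $(\varrho,\sigma)$, where $\varrho=\varrho(c,\theta)$.

If $\varrho$ is irrational, then $\Gamma$ is invariant by (F3), and we put $\sigma=0$.

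If $\varrho=P/Q$, the unique minimal periodic orbit cuts the circle into $Q$ arcs, which $F$ permutes cyclically. Over each arc, the orbits of $\Gamma$ are all advancing or all receding, since otherwise two of them would cross. Let $\sigma$ be the fraction of advancing arcs.

If $\sigma>0$, the iterates of an advancing piece form an upper graph $\Gamma^+$. If $\sigma<1$, we obtain a lower graph $\Gamma^-$ in the same way. When both exist, the $Q$ regions between them have equal areas. Therefore
$$c=\sigma\,c(\Gamma^+)+(1-\sigma)\,c(\Gamma^-),\tag{5.3}$$
where $c(\cdot)$ denotes the class and terms of weight zero are omitted.

**Proposition 5.4.** *If $p$ is typical and $c$ is blocked, then $\varrho(c,\theta)$ does not depend on $\theta$. Moreover, all $c$-graphs with $\theta\in\mathbb Q^d$ have the same label.*

*Proof.* Fix a rational $P/Q$. To each $c$-graph with $\theta\in\mathbb Q^d$ assign the number $\hat\sigma=1$, $\sigma$ or $0$, according as $\varrho(c,\theta)>P/Q$, $=P/Q$ or $<P/Q$. It suffices to prove that $\hat\sigma$ is constant for every $P/Q$.

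Suppose it is not. It takes finitely many values, and $\mathbb T^d$ is connected. So some $\theta^*$ is a limit both of phases with $\hat\sigma=\sigma_1$ and of phases with $\hat\sigma=\sigma_2>\sigma_1$. By continuity, $\varrho(c,\theta^*)=P/Q$.

At each of these phases, $c$ is a convex combination of the classes of at most two invariant graphs. Weight $\hat\sigma$ is carried by graphs with $f^Q\ge\mathrm{id}+P$, and the remaining weight by graphs with $f^Q\le\mathrm{id}+P$.

Pass to the limit. Since $\sigma_2>0$ and $\sigma_1<1$, the phase $\theta^*$ has both an upper graph $\Gamma^+$ and a lower graph $\Gamma^-$. By their uniqueness, (5.3) holds for this one pair with both $\sigma=\sigma_1$ and $\sigma=\sigma_2$. Hence $c(\Gamma^+)=c(\Gamma^-)$, and so $\Gamma^+=\Gamma^-$. This graph consists of minimal periodic orbits, contrary to Lemma 5.2. ∎

## 6. Approximate Dilations

This section is needed only for Theorem 1.2. We show that a small change of the forcing can imitate a dilation of the phase plane to arbitrarily high order. Write $F_q$ for the period map of (1.1), and put
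$$\Lambda_s(x,y)=\sqrt{1+s}\,(x,y).$$

**Lemma 6.1.** *Let $q$ be smooth and $T$-periodic, and let $r,N\in\mathbb N$. Let $\tau$ be small, with $T/\tau\in\mathbb N$. There are smooth $T$-periodic forcings $q_s$, $0\le s\le\tau^{2r+9}$, such that $\|q_s-q\|_{C^r}\le C\tau$ and, on any fixed compact set,*
$$|\Lambda_sF_{q_s}\Lambda_s^{-1}-F_{q_0}|\le C\tau^N.$$

*Proof.* Put $\lambda=\sqrt{1+s}$. On the space of $(x,y,t)$ consider
$$V_0=\partial_t+y\partial_x+(q(t)/\lambda-x^3)\partial_y,\qquad V_1=\partial_y.$$
Then
$$V_2=[[V_1,V_0],V_0]=-3x^2\partial_y,\qquad V_3=[V_2,V_0]=-3x^2\partial_x+6xy\partial_y,$$
and $[V_2,V_3]=-36x^3\partial_y$. Thus $-x^3\partial_y=W(V_0,V_1)$ for a fixed Lie polynomial $W$, of degree $5$ in the first variable and $2$ in the second.

Let $G$ be the free nilpotent Lie group of step $N$ with generators $e_0,e_1$. Let $G_1$ be the subgroup whose Lie algebra is the ideal generated by $e_1$. For a function $g$ on $[0,1]$, let $\mathrm{End}_\beta(g)=k(1)$, where
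$$k'(u)=k(u)\big(e_0+\beta W(e_0,e_1)+g(u)e_1\big),\qquad k(0)=1.$$
This point lies in the coset $G_1\exp(e_0)$.

We claim that $\mathrm{End}_0$ is a submersion into this coset at some $g_0\in C_c^\infty(0,1)$. First take $g$ continuous and nowhere differentiable. After right translation, the range of $d\,\mathrm{End}_0(g)$ is spanned by the vectors $\mathrm{Ad}_{k(u)}e_1$. Let a linear functional $\ell$ annihilate them. If $\ell(\mathrm{Ad}_{k(u)}Z)\equiv0$, differentiation gives
$$\ell(\mathrm{Ad}_k[e_0,Z])+g\,\ell(\mathrm{Ad}_k[e_1,Z])=0.$$
Both coefficients are $C^1$ in $u$ and $g$ is nowhere differentiable, so both vanish identically. Such elements $Z$ therefore form an ideal containing $e_1$, and $\ell$ vanishes on the Lie algebra of $G_1$. Being a submersion is an open condition on $g\in L^1$, which proves the claim.

By the implicit function theorem, for small $\beta$ there are $g_\beta\in C_c^\infty(0,1)$, in a bounded subset of a fixed finite-dimensional space, with
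$$\mathrm{End}_0(g_\beta)=\mathrm{End}_\beta(g_0).\tag{6.1}$$

Now put $a=\tau^{r+1}/\lambda$ and $\beta=s\tau^{-6}a^{-2}\le2\tau$. Substitute $e_0=\tau V_0$ and $e_1=\tau aV_1$. Then
$$e_0+\beta W(e_0,e_1)=\tau(V_0-sx^3\partial_y).$$
Extend $g_\beta$ with period $1$, and define
$$q_s(t)=q(t)/\lambda+a\,g_\beta(t/\tau).$$
Then $\|q_s-q\|_{C^r}\le C\tau$. On each interval $[j\tau,(j+1)\tau]$, the two sides of (6.1) correspond to the equations
$$\ddot x+x^3=q_s(t)\qquad\text{and}\qquad \ddot x+(1+s)x^3=q_0(t)/\lambda.$$
By (6.1), the iterated-integral expansions of their flows agree on all words of length at most $N$ in $e_0,e_1$. The longer words and the remainders are $O(\tau^{N+1})$.

Composing $T/\tau$ steps, we find that the two period maps differ by $O(\tau^N)$. Finally, $x\mapsto\lambda x$ turns the second equation into $\ddot x+x^3=q_0(t)$. ∎

## 7. Proof of the Theorems

### Proof of Theorem 1.1

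Take $p$ typical and such that $\widehat{p^2}(k)\ne0$ for every $k\in\mathbb Z^d$. These conditions define a residual set. Fix $B>\sup|p|$ and a ball $U_1\subset\mathbb R^d\setminus\{0\}$.

Let $k\ne0$, and let $\omega\in U_1$ be rational with $k\cdot\omega=0$. As a function of $\theta$, the time average $\langle p_\theta^2\rangle$ has $k$-th Fourier coefficient $\widehat{p^2}(k)$. Its oscillation is therefore at least $|\widehat{p^2}(k)|$. By Proposition 3.2, $\varrho(c,\cdot)$ is not constant once $c\ge c(k)$, where $c(k)$ does not depend on $\omega$. Proposition 5.4 now gives:

$(**)$ *If $\omega\in U_1$ is rational and $k\cdot\omega=0$, then no $c\ge c(k)$ is blocked.*

List the nonzero integer vectors as $l_1,l_2,\dots$. Choose a rational $\omega_1\in U_1$ and a nonzero integer vector $k_1\perp\omega_1$. Suppose we have a ball $U_j$, a rational $\omega_j\in U_j$, and a nonzero integer vector $k_j\perp\omega_j$.

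Since $d\ge3$, there is an integer vector $k_{j+1}\perp\omega_j$ that is not parallel to $l_j$. By $(*)$ and $(**)$, for all $\omega$ near $\omega_j$, no $c$ in the interval
$$\mathcal J_j=[\,c(k_j),\ c(k_j)+c(k_{j+1})+j\,]$$
is blocked. In this neighbourhood choose a rational $\omega_{j+1}\in U_j$ with $k_{j+1}\cdot\omega_{j+1}=0$ and $l_j\cdot\omega_{j+1}\neq0$. Then choose a ball $U_{j+1}\ni\omega_{j+1}$ whose closure lies in the neighbourhood, lies in $U_j$, and misses $l_j^\perp$.

Any $\omega\in\bigcap_j U_j$ is rationally independent. The intervals $\mathcal J_j$ cover $[c(k_1),\infty)$, so no large $c$ is blocked for $\omega$. Proposition 4.1 applies. Since $U_1$ was arbitrary, the theorem follows. ∎

### Proof of Theorem 1.2

Fix $B$ and $c_1>c_*(B)$. Among the pairs $(p,\omega)$ with $\sup|p|<B$, consider those for which no $c\in[c_*,c_1]$ is blocked. They form an open set by $(*)$. It suffices to prove that this set is dense. The theorem then follows from Baire's theorem and Proposition 4.1, because rationally independent vectors are residual.

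Fix a smooth $p$, a rational $\omega\neq0$ and $r\in\mathbb N$. Since $d\ge2$, there are $\theta_1,\theta_2,\theta_3\in\mathbb Q^d$ on three distinct closed orbits of the flow $\theta+\omega t$. Apply Lemma 6.1 to each $p_{\theta_i}$ with $N=9(2r+9)$, and call the resulting forcings $q^i_s$. Put
$$\epsilon=\tau^{2r+9},\qquad R=\tau^N=\epsilon^9.$$

For $s=(s_1,s_2,s_3)\in[0,\epsilon]^3$, extend the differences $q^i_{s_i}-p_{\theta_i}$ from the three orbits to $\mathbb T^d$ by fixed cutoffs. Then approximate by a typical function. This gives a typical $p^s\in C^\infty(\mathbb T^d)$ with
$$\|p^s-p\|_{C^r}\le C\tau,\qquad |p^s_{\theta_i}-q^i_{s_i}|\le R.$$

Suppose that each $p^s$ has a blocked class $c(s)\in[c_*,c_1]$. By Proposition 5.4, this class has a label that is the same at $\theta_1,\theta_2,\theta_3$. Order the labels lexicographically, and put
$$z_i(s)=(1+s_i)\,c(s).$$
We claim that
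$$\text{label}(s)\le\text{label}(s')\quad\Longrightarrow\quad z_i(s)\le z_i(s')+CR^{1/4}\qquad(i=1,2,3).\tag{7.1}$$

Take the invariant graphs of $p^s_{\theta_i}$ from Section 5.3, and apply $\Lambda_{s_i}$ to them. This multiplies their classes by $1+s_i$. By Lemma 6.1, the new graphs are invariant under a map within $CR$ of $F_{q_0^i}$. Their images under the flow of $q_0^i$ are uniformly Lipschitz graphs for $0\le t\le T$, because the two flows are $C^1$-close and $\Lambda_{s_i}$ is close to the identity. The same holds for $s'$.

Lemma 5.3 thus applies to a graph coming from $s$ and a graph coming from $s'$. It shows that the first lies below the second, up to $CR^{1/4}$, unless one of the following occurs:

- the first has the larger rotation number;
- the rotation numbers are the same rational, the first graph is upper, and the second is lower.

This proves (7.1) when the rotation numbers differ or are irrational. When they are the same rational and $\sigma\le\sigma'$, use (5.3). Compare upper with upper with weight $\sigma$, lower with upper with weight $\sigma'-\sigma$, and lower with lower with weight $1-\sigma'$. This gives (7.1) in the remaining case.

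Put $\eta=R^{1/4}$. By (7.1), two vectors $z(s)$ whose coordinate sums differ by at most $\eta$ are within $C\eta$ of each other. So all the vectors $z(s)$ are covered by $O(1/\eta)$ cubes of side $C\eta$. Their images under the Lipschitz map $z\mapsto(z_2/z_1,z_3/z_1)$ are covered by a set of area $O(\eta)=O(\epsilon^{9/4})$.

For $s_1=0$, however, these images are the points $(1+s_2,1+s_3)$, which fill a square of area $\epsilon^2$. This is impossible for small $\tau$. Hence some $p^s$ has no blocked class in $[c_*,c_1]$, and density follows. ∎

**Remark 2.** In Theorem 1.1, the frequency $\omega$ is a limit of rational vectors $\omega_j$. For each $\omega_j$, all solutions are bounded by Morris's theorem. The escaping solutions exist only in the limit.
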